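# An exponential Horrocks criterion for hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the rank of a non-split arithmetically Cohen–Macaulay bundle on a smooth hypersurface of fixed degree grows exponentially with the dimension. This holds for every smooth hypersurface and in every characteristic. For each fixed degree, it establishes the Buchweitz–Greuel–Schreyer conjecture up to the constant in the exponent. The proof works modulo a large prime $p$ and restricts the $p$-th external power of a complex to a linear space of polynomial curves.

## 1. Introduction

Let $X\subset\mathbb P^{n+1}$ be a smooth hypersurface of degree $d\ge2$ and dimension $n\ge 2$ over an algebraically closed field. A vector bundle $E$ on $X$ is *ACM* if $H^i(E(m))=0$ for all $m$ and all $0<i<n$. It *splits* if it is a sum of bundles $\mathcal O_X(a)$.

On projective space every ACM bundle splits, by Horrocks' theorem. Madonna [M] studied how much of this criterion survives for rank two bundles on hypersurfaces in $\mathbb P^4$. The general answer is predicted by a conjecture from 1987.

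**Conjecture** (Buchweitz–Greuel–Schreyer [BGS]). *A non-split ACM bundle on $X$ has rank at least $2^{\lfloor (n-1)/2\rfloor}$.*

### Previous results

- The conjecture holds for quadrics (Knörrer [Kn]).
- In characteristic zero, ACM bundles of rank two or three split when $n\ge5$ (Kleppe [Kl], Tripathi [T]). There are sharper results in these ranks on general hypersurfaces [KRR, RT].
- Erman [Er] proved the matrix factorization form of the conjecture for the generic polynomial of given degree and strength.
- For Ulrich bundles, which are the ACM bundles with a linear presentation, Bläser–Eisenbud–Schreyer [BES] proved the lower bound $\sqrt{n+2}-1$. Lopez–Raychaudhury–Takahashi [LRT] recently obtained a bound linear in $n$, and [U1, U2] give divisibility conditions on the rank.

The recent progress on Ulrich bundles exploits the fact that their Chern character is essentially determined. An arbitrary ACM bundle can have the Chern character of a split bundle. For arbitrary ACM bundles I know of no earlier superlinear bound in any degree $d\geq3$.

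### New results

**Theorem A.** *Let $E$ be a non-split ACM bundle on $X$. In characteristic zero,*
$$\operatorname{rank}E\ \ge\ \frac1{2d}\exp\Big(\frac{n+2}{\pi(d-1)}\Big).$$
*In every characteristic, $\operatorname{rank}E\ge\frac1{2d}\exp\big(\frac{n+1}{4(d-1)}\big)$.*

For example, on any smooth complex cubic $n$-fold, every ACM bundle of rank less than $1.17^{\,n+2}/6$ splits.

The local form of the conjecture concerns matrix factorizations. Let $k$ be any field and put
$$\kappa=1/\pi\ \text{ if }\operatorname{char}k=0,\qquad \kappa=1/4\ \text{ otherwise}.$$
Write $\mathfrak m=(x_1,\dots,x_N)$, where $N\geq1$. A *reduced matrix factorization* of $f$ of size $s\ge1$ is a pair of $s\times s$ matrices $\Phi,\Psi$ with entries in $\mathfrak m$ such that $\Phi\Psi=\Psi\Phi=f\cdot I$.

**Theorem B.** *Suppose $f\in k[[x_1,\dots,x_N]]$ has a reduced matrix factorization of size $s$.*

1. *If $f$ has finite Milnor number $\mu$, then $s\ge\frac12\exp(\kappa N/\mu^{1/N})$.*
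2. *If $f$ is a form of degree $d$ whose partial derivatives cut out a locus of codimension $c\ge1$ in $\mathbb A^N$, then $s\ge\frac12\exp(\kappa c/(d-1))$.*

Both theorems follow from a result on complexes. Throughout, complexes are $\mathbb Z/2$-graded, tensor products follow the Koszul sign rule, and $h(C)$ is the total $k$-dimension of the homology of $C$.

**Theorem C.** *Let $A$ be a nonzero complex of free $k[[x_1,\dots,x_N]]$-modules of finite total rank $r$, whose differential has entries in $\mathfrak m$. Suppose $g_1,\dots,g_N\in\mathfrak m$ act null-homotopically on $A$ and generate an ideal of finite colength $\lambda^N$. Then $r\ge\exp(2\kappa N/\lambda)$.*

We add two complements that are useful when $d$ is large compared with $n$.

**Theorem D.** *Over $\mathbb C$:*

1. *Every non-split ACM bundle on $X$ has rank at least $n/2$.*
2. *Every nonzero Ulrich bundle on $X$ has rank at least $1.12^{\,n+2}/(2d)$.*

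The method also applies to Halperin's toral rank conjecture, which predicts the lower bound $2^N$ in the next statement. The known unconditional bounds there are linear in $N$ [Am]; see [Z] for refinements involving the dimension.

**Theorem E.** *If a torus of rank $N\geq1$ acts smoothly with finite stabilizers on a nonempty closed manifold $M$, then*
$$\dim H^*(M;\mathbb Q)\ge\exp\Big(\frac{N^2}{\pi e\dim M}\Big).$$

The conjectured base $\sqrt2$ is not obtained here, and the base in Theorem A depends on $d$.

### The method

Walker [W] bounded Betti numbers using the involution on a tensor square. VandeBogert [V] replaced its trace by Tate cohomology in characteristic two. The analogous argument with the $p$-th tensor power gives only $r\ge(2p/\lambda)^{N/p}$ in Theorem C. This bound tends to $1$ as $p\to\infty$, so it says nothing in characteristic zero.

The $p$-th tensor power is the restriction of the external power to the diagonal of $(\mathbb A^N)^p$. We restrict instead to the linear space
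$$\{(\gamma(0),\dots,\gamma(p-1)) : \gamma:\mathbb A^1\to\mathbb A^N\text{ polynomial of degree}<j\},$$
with $j$ proportional to $p$. Tate cohomology then gives a lower bound for the homology that is exponential in $pN$, and this survives taking $p$-th roots.

## 2. Representations of a group of order $p$

In §§2–3, $k$ has characteristic $p>0$. We may and do assume it algebraically closed. Let $\Gamma=\langle\sigma\rangle$ have order $p$, and put $z=\sigma-1$.

The indecomposable $k\Gamma$-modules are $J_i=k[z]/(z^i)$ for $1\le i\le p$, and $J_p$ is free. Free, projective and injective modules coincide. The tensor product of a free module with any module is free.

For finite-dimensional modules, define a function $\delta$, additive on direct sums, by
$$\delta(J_i)=\frac{\sin(i\pi/p)}{\sin(\pi/p)}.$$
This is the Frobenius–Perron dimension in the Verlinde category. It has the following properties.

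- $\delta(M)=0$ exactly when $M$ is free. The number $b(M)$ of non-free indecomposable summands of $M$ satisfies $b(M)\ge\delta(M)/p$.
- If $0\to M'\to F\to M''\to0$ is exact and $F$ is free, then $\delta(M')=\delta(M'')$. Indeed, the syzygy of $J_i$ is $J_{p-i}$.
- $\delta(M\otimes M')=\delta(M)\delta(M')$. Indeed, $J_2\otimes J_i\cong J_{i-1}\oplus J_{i+1}$ for $i<p$. This shows that $J_2$ generates the representation ring, and that the formula holds for $M=J_2$.

Fix an odd integer $j=2\ell+1\le p$ and put $m=p-j$. Let $\Gamma$ permute the variables of $k[y]=k[y_0,\dots,y_{p-1}]$ cyclically. Let $U\cong J_m$ be the image of $z^j$ on the linear forms. Put
$$Q=k[y]/(U),\qquad \nu=y_0y_1\cdots y_{p-1},\qquad \beta_j=\delta\big(\textstyle\bigwedge^{\bullet} U\big).$$
Since $1,\sigma,\dots,\sigma^{j-1}$ is a basis of $k[\sigma]/(z^j)$, the ring $Q$ is the polynomial ring on $y_0,\dots,y_{j-1}$. Each $y_a$ is nonzero in $Q$, so $\nu$ is a nonzerodivisor on $Q$.

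The module decompositions behind the next two lemmas are due to Almkvist and Fossum [AF]. We include proofs.

**Lemma 1.** *We have*
$$\beta_j=\frac{p}{\prod_{b=1}^{\ell}\big(2\sin(\pi b/p)\big)^2}\ \ge\ \Big(\frac{ep}{\pi j}\Big)^j .$$
*In particular $\beta_1=p$.*

*Proof.* Let $V$ be the standard representation of $SL_2$, and embed $\Gamma$ in $SL_2$ by a unipotent matrix. Then $V$ restricts to $J_2$, and $\operatorname{Sym}^{m-1}V$ restricts to $J_m$. We interpret the latter as zero if $m=0$.

Since $m<p$, the module $L=\bigwedge^\bullet\operatorname{Sym}^{m-1}V$ is a sum of direct summands of tensor powers of $V$. Such modules are tilting modules, and tilting modules are determined by their characters [J, II.E].

Write the character of $L$ as $(F_+-F_-)(u+u^{-1})$, where $F_\pm$ are polynomials with nonnegative integer coefficients. Then $L\oplus F_-(V)\cong F_+(V)$. Put $\xi=e^{\pi i/p}$, so that $\delta(J_2)=\xi+\xi^{-1}$. It follows that $\delta(L)$ is the value of the character at $\xi$:
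$$\beta_j=\prod_{a=0}^{m-1}(1+\xi^{m-1-2a})=\prod_{b=\ell+1}^{p-\ell-1}(1-\xi^{2b}).$$
Since $\prod_{b=1}^{p-1}(1-\xi^{2b})=p$, this gives the stated equality.

The bound $\sin t\le t$ now gives $\beta_j\ge p^j/\big((2\pi)^{j-1}\ell!^2\big)$. By concavity of the logarithm, the sequence $\ell!\,\big((\ell+\frac12)/e\big)^{-\ell-1/2}$ is increasing. By Stirling's formula its limit is $\sqrt{2\pi}$. Hence $\ell!^2\le2\pi(j/2e)^j$, which proves the inequality. ∎

**Lemma 2.** *Let $B_1=\bigoplus_{i<p}Q_i$. Then $\delta(B_1)=\beta_j$. The maps $k[\nu]\to k[y]$ and $k[\nu]\otimes B_1\to Q$ are injective, and their cokernels are free $k\Gamma$-modules.*

*Proof.* The only monomials fixed by $\Gamma$ are the powers of $\nu$. This proves the assertion about $k[\nu]\to k[y]$. It also shows that the ring $\bar R=k[y]/(\nu)$ is $k\Gamma$-free in each positive degree.

A basis of $U$ together with $\nu$ is a homogeneous regular sequence. The Koszul complex of $U$ on $\bar R$ therefore gives, for $i\geq1$, an exact sequence
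$$0\to\textstyle\bigwedge^iU\to\bigwedge^{i-1}U\otimes\bar R_1\to\dots\to\bar R_i\to(Q/\nu Q)_i\to0 .$$
All its inner terms are free. Hence $\delta((Q/\nu Q)_i)=\delta(\bigwedge^iU)$, and this also holds for $i=0$.

Summing over $i<p$ gives $\delta(B_1)=\beta_j$. For $i\ge p$ we have $\bigwedge^iU=0$, so $(Q/\nu Q)_i$ is free. Thus each injection $\nu:Q_i\to Q_{i+p}$ has free cokernel. The same holds for composites of these injections, which proves the last assertion. ∎

Now let $S=k[x_1,\dots,x_N]$ and
$$R=S^{\otimes p}=k[x_{i,a}:1\le i\le N,\ a\in\mathbb Z/p],\qquad \sigma x_{i,a}=x_{i,a+1}.$$
Define
$$O=R/(z^jx_{i,a}:\text{all } i,a).$$
Equivariantly, $R=k[y]^{\otimes N}$ and $O=Q^{\otimes N}$. In particular, $O$ is the polynomial ring on the $jN$ variables $x_{i,a}$ with $0\le a<j$. Put $B=B_1^{\otimes N}\subset O$, so that $\delta(B)=\beta_j^N$.

**Lemma 3.** *The multiplication map $R\otimes_kB\to O$ is surjective, and its kernel is $k\Gamma$-free.*

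*Proof.* The map is surjective because $1\in B$. Put $P=k[\nu]^{\otimes N}\subset R$. The injections of Lemma 2 split over $k\Gamma$. Taking tensor products shows that $P\otimes B$ embeds with free cokernel in both $R\otimes B$ and $O$. The kernel in question is therefore isomorphic to the kernel of
$$(R\otimes B)/(P\otimes B)\longrightarrow O/(P\otimes B).$$
This is a surjection of free $k\Gamma$-modules, so its kernel is free. ∎

## 3. A lower bound for homology

For a complex $A$ of flat $S$-modules, define
$$A_{[j]}=A^{\otimes_k p}\otimes_RO .$$
This is a complex of flat $O$-modules. The following inequality is the central step of the paper.

**Theorem 4.** *If $h(A)<\infty$, then $h(A_{[j]})\ge\beta_j^N\,h(A)$.*

We use a Tate construction with a deformation parameter, in the spirit of [V]. Let $(C,\partial)$ be any complex of $k\Gamma$-modules. On the space $(C\oplus C)((t))$ of formal Laurent series, the operator
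$$(u,v)\longmapsto(\partial u+tz^{p-1}v,\ -\partial v+tzu)$$
has square zero, since $z^p=0$. Let $\tau(C)$ be its homology, a vector space over $k((t))$.

**Lemma 5.**

1. *A short exact sequence of complexes induces a long exact sequence for $\tau$.*
2. *Suppose $\partial=0$. If $C$ is free, then $\tau(C)=0$. If $C$ is finite-dimensional, then $\dim\tau(C)=2b(C)$.*
3. *$\dim\tau(C)\le2h(C)$.*

*Proof.* Part (1) holds because $C\mapsto C((t))$ is exact. Part (2) follows from the formula
$$\tau(C)=\big(\ker z/\operatorname{im}z^{p-1}\ \oplus\ \ker z^{p-1}/\operatorname{im}z\big)((t)),$$
which is valid when $\partial=0$.

For (3), assume $h(C)<\infty$ and put $Y=(C\oplus C)[[t]]$. Multiplication by $t$ is injective on $Y$, so $H(Y)/tH(Y)$ embeds in $H(Y/tY)=H(C)^{\oplus2}$. Choose at most $2h(C)$ cycles $y_i$ whose classes span $H(Y)/tH(Y)$.

Every cycle of $Y$ is then a $k$-linear combination of the $y_i$, plus a boundary, plus $t$ times a cycle. Iterating and summing $t$-adically shows that the $y_i$ generate $H(Y)$ over $k[[t]]$. Now invert $t$. ∎

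**Lemma 6.** *Let $G$ be a $\Gamma$-equivariant complex of flat $R$-modules. Let $M$ be an equivariant $R$-module that is free over $k\Gamma$. Then $\tau(G\otimes_RM)=0$.*

*Proof.* First let $F$ be any free $k\Gamma$-module, and let $Z\subset G$ be the cycles. Both $Z\otimes_kF$ and $(G/Z)\otimes_kF$ are $k\Gamma$-free and have zero differential. By Lemma 5, $\tau(G\otimes_kF)=0$.

Let $W$ be the space of linear forms in $R$. The Koszul complex of the operators $w\otimes1-1\otimes w$ on $G\otimes_kM$, for $w\in W$, computes $\operatorname{Tor}^R(G,M)$ for the underlying modules. By flatness, we get an exact sequence of equivariant complexes
$$0\to G\otimes_k\textstyle\bigwedge^{pN}W\otimes_kM\to\dots\to G\otimes_kW\otimes_kM\to G\otimes_kM\to G\otimes_RM\to0 .$$
Each $\bigwedge^iW\otimes_kM$ is $k\Gamma$-free, so $\tau$ vanishes on all terms before the last. By Lemma 5(1), it vanishes on the last term too. ∎

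*Proof of Theorem 4.* Let $G=A^{\otimes_kp}$, with $\Gamma$ permuting the factors cyclically. It is flat over $R$. Let $M$ be the kernel in Lemma 3. The sequence
$$0\to G\otimes_RM\to G\otimes_kB\to A_{[j]}\to0$$
is exact, so Lemma 6 gives $\tau(A_{[j]})\cong\tau(G\otimes_kB)$.

As a complex of vector spaces, $A$ has $H(A)$ as a direct summand. Hence $H(A)^{\otimes p}$, with zero differential, is an equivariant direct summand of $G$.

Choose a basis of $H(A)$ consisting of even and odd vectors. For each basis vector $v$, the tensor $v^{\otimes p}$ is fixed by $\Gamma$, because $(-1)^{p-1}=1$ in $k$. The remaining basis tensors span a $\Gamma$-stable complement. Thus $G\otimes_kB$ has $B^{\oplus h(A)}$, with zero differential, as a direct summand. Lemma 5 now gives
$$h(A_{[j]})\ \ge\ \tfrac12\dim\tau(G\otimes_kB)\ \ge\ h(A)\,b(B)\ \ge\ h(A)\,\beta_j^N/p .$$

To remove the factor $1/p$, apply this inequality to $A^{\otimes_k a}$, a complex in $aN$ variables. We have $(A^{\otimes a})_{[j]}\cong(A_{[j]})^{\otimes a}$, so the Künneth formula gives
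$$h(A_{[j]})^a\ge h(A)^a\beta_j^{aN}/p.$$
Take $a$-th roots and let $a\to\infty$. ∎

## 4. Proofs of Theorems A, B and C

Now $k$ is any field and $S=k[x_1,\dots,x_N]$. An *admissible complex of type $(N,r,\mu)$* consists of the following data:

- an étale $S$-algebra $S'$ with $S'/\mathfrak mS'=k$;
- a complex $A$ of free $S'$-modules of total rank $r\ge1$, whose differential has entries in $\mathfrak mS'$;
- elements $g_1,\dots,g_N\in\mathfrak mS'$ acting null-homotopically on $A$, such that $S'/(g)$ has $k$-dimension $\mu$ and the $x_i$ are nilpotent in it.

The algebra $S'$ serves only to handle power series. For Theorem A, the case $S'=S$ suffices.

**Lemma 7.** *Let $A$ be admissible of type $(N,r,\mu)$.*

1. *$1\le h(A)\le r\mu/2^N$.*
2. *In characteristic $p$, the complex $A_{[j]}$ is admissible of type $(jN,r^p,\mu^j)$.*

*Proof.* (1) The $g_i$ form a regular sequence at their unique common zero. So the Koszul complex $K(g)$ is a finite resolution of $S'/(g)$, and $A\otimes K(g)$ has the same homology as $A/(g)A$.

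The complex $A\otimes K(g)$ is obtained from $A$ by taking $N$ successive cones of null-homotopic maps. Each cone doubles the homology. Therefore
$$2^Nh(A)=h(A/(g)A)\le r\mu .$$
If $A$ were acyclic, then $A\otimes K(x)$ would be acyclic, and so would $A/\mathfrak mA$. But $A/\mathfrak mA$ is nonzero and has zero differential.

(2) The algebra $O'=S'^{\otimes p}\otimes_RO$ is étale over $O$, and its fibre at the origin is $k$. The complex $A_{[j]}$ is free of rank $r^p$ over $O'$, and its differential vanishes at the origin.

The $jN$ copies of the $g_i$ coming from the factors $a=0,\dots,j-1$ act null-homotopically on $A_{[j]}$. Modulo these elements, all the variables $x_{i,a}$ $(a<j)$ of $O$ are nilpotent. The quotient can therefore be computed in the completion $k[[x_{i,a}:a<j]]$ of $O'$. There it equals $(S'/(g))^{\otimes j}$, of dimension $\mu^j$. ∎

### Proof of Theorem C

*Reduction to an admissible complex.* Regard
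$$\partial^2=0,\qquad \partial h_i+h_i\partial=g_i$$
as polynomial equations in the $g_i$ and in the entries of the differential $\partial$ and of the homotopies $h_i$. By Artin approximation [Ar, Theorem 1.10], a formal solution can be approximated to any order by a solution in the henselization of $S_{\mathfrak m}$. By Nakayama's lemma, a close enough approximation does not change the ideal $(g)$ in $k[[x]]$.

The new solution is defined on an étale neighbourhood of the origin. Shrink this neighbourhood so that its base point is the only zero of $(x)$ and the only zero of $(g)$. We obtain an admissible complex of type $(N,r,\lambda^N)$, again denoted $A$. Note that $\lambda\ge1$.

*The basic inequality.* Suppose $\operatorname{char}k=p$. Let $j\le p$ be odd, and let $q=p^a$ with $a\ge0$. Apply the operation $[j]$ to $A$, and then apply the operation $[1]$ a further $a$ times.

By Lemma 7(2), the resulting complex $A'$ is admissible of type $(jN,r^{pq},\lambda^{jN})$. Theorem 4 and Lemmas 1 and 7(1) give
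$$\Big(\frac{ep}{\pi j}\Big)^{jN}q^{jN}\ \le\ h(A')\ \le\ r^{pq}\Big(\frac\lambda2\Big)^{jN}.$$
Put $y=2pq/(\pi\lambda)$ and $\varphi(u)=u\log(e/u)$. Taking logarithms gives
$$\log r\ \ge\ \frac{2N}{\pi\lambda}\,\varphi(j/y).\tag{$*$}$$

*Positive characteristic.* Choose $q$ with $q\le\lambda<pq$, so that $2/\pi<y\le2p/\pi$. If $y\le2$, take $j=1$. If $y>2$, then $p\ge5$, and we take an odd $j$ with $|j-y|\le1$; this $j$ is less than $p$.

In both cases $1/2\le j/y\le\pi/2$. The function $\varphi$ is concave and exceeds $0.84$ at both ends of this interval. So $(*)$ gives $\log r\ge N/(2\lambda)$.

*Characteristic zero.* The algebra $S'$, the complex, the $g_i$ and the homotopies are all defined over a finitely generated subring $k_0\subset k$. After enlarging $k_0$ and inverting one element, we may assume that:

- the model of $S'$ is étale over $k_0[x]$, with quotient $k_0$ modulo $\mathfrak m$;
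- its quotient by $(g)$ is $k_0$-free of rank $\lambda^N$, and the $x_i$ are nilpotent in it.

For all but finitely many primes $p$, the ring $k_0$ has a residue field of characteristic $p$. Over that field we obtain an admissible complex of the same type. Hence $(*)$ holds for all large $p$ and all odd $j\le p$.

Take $q=1$, let $j$ be an odd integer nearest to $y=2p/(\pi\lambda)$, and let $p\to\infty$. Then $j/y\to1$ and $\varphi(1)=1$. Thus $\log r\ge2N/(\pi\lambda)$. ∎

### Proof of Theorem B

Put $D=\begin{pmatrix}0&\Phi\\ \Psi&0\end{pmatrix}$, so that $D^2=f$. Let $A$ be the $\mathbb Z/2$-graded module of all $2s\times2s$ matrices, with differential the graded commutator $[D,-]$. This is a complex of rank $4s^2$ whose differential has entries in $\mathfrak m$.

Differentiating $D^2=f$ gives
$$D\,\frac{\partial D}{\partial x_i}+\frac{\partial D}{\partial x_i}\,D=\frac{\partial f}{\partial x_i}.$$
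So left multiplication by $\partial D/\partial x_i$ is a null-homotopy for $\partial f/\partial x_i$ on $A$. Theorem C gives $4s^2\ge\exp(2\kappa N/\mu^{1/N})$, which is (1).

For (2), extend $k$ so that it is algebraically closed. Restrict $A$ to a general $c$-dimensional linear subspace. On this subspace the restricted partials vanish simultaneously only at the origin, and they still act null-homotopically. Then $c$ general linear combinations of them generate an ideal of colength $(d-1)^c$. Apply Theorem C in $c$ variables with $\lambda=d-1$. ∎

### Proof of Theorem A

Write $X=\{f=0\}$ and $N=n+2$. Removing summands $\mathcal O_X(a)$ only lowers the rank, so assume $E$ has none. Then $\bigoplus_mH^0(E(m))$ is a nonzero graded maximal Cohen–Macaulay $S/(f)$-module without free summands. By [Ei], it is the cokernel of $\Phi$ for a reduced homogeneous matrix factorization $(\Phi,\Psi)$ of $f$, of some size $s$.

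Up to a scalar, $\det\Phi=f^{\operatorname{rank}E}$. The entries of $\Phi$ lie in $\mathfrak m$, so
$$s\le d\cdot\operatorname{rank}E.$$

In characteristic zero, the partials of $f$ vanish simultaneously only at the origin, so $c=n+2$. In any characteristic, their zero locus is a cone meeting $\{f=0\}$ only at the origin, so $c\ge n+1$. Theorem B(2) completes the proof. ∎

## 5. Proof of Theorem D

**(1)** Let $E$ be a non-split ACM bundle of rank $\rho$, and suppose $2\rho<n$. Restricting its resolution on $\mathbb P^{n+1}$ to $X$ gives an exact sequence
$$0\to E(-d)\to F_1\to F_0\to E\to0$$
with $F_0$ and $F_1$ split. Let $\eta\in H^2(\mathcal End(E)(-d))$ be its class.

Tensor the sequence with $E^\vee$. Multiplication by $\eta$ is the composite of the two connecting maps. The bundles $E^\vee\otimes F_i$ are ACM. So, in every twist, multiplication by $\eta$ is injective on $H^i(\mathcal End(E))$ for $1\le i\le n-2$.

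Moreover $\eta\ne0$, because $F_0\to E$ does not split and $H^1(E^\vee\otimes F_1)=0$. It follows that $\eta^\rho\ne0$.

Represent $\eta$ by a $\bar\partial$-closed $(0,2)$-form $\Theta$ with values in $\mathcal End(E)(-d)$. In a holomorphic frame, $\Theta$ is a $\rho\times\rho$ matrix of commuting $\bar\partial$-closed forms. The Cayley–Hamilton theorem gives
$$\Theta^\rho=\sum_{i=1}^{\rho}c_i\,\Theta^{\rho-i},$$
where $c_i$ is a global $\bar\partial$-closed $(0,2i)$-form with values in $\mathcal O_X(-id)$. Since $0<2i<n$, each $c_i$ is exact. Hence $\eta^\rho=0$, a contradiction.

**(2)** We use a twisted version of Walker's trace argument [W]. An Ulrich bundle of rank $\rho$ gives a reduced matrix factorization of size $s=\rho d$, with $\Phi$ linear and $\Psi$ of degree $d-1$. View $D(x)$ as an odd operator on $V=V_0\oplus V_1=\mathbb C^s\oplus\mathbb C^s$.

Put $N=n+2$, $w=e^{2\pi i/(9d)}$ and $\zeta=w^9$. Let $\gamma$ act by $1$ on $V_0$ and by $\zeta$ on $V_1$. Then $D(\zeta x)=\gamma^{-1}D(x)\gamma$.

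On $T=S\otimes V^{\otimes9}$ define
$$\partial(x)=\sum_{a=0}^8D_a(w^ax),$$
where $D_a$ acts on the $a$-th factor. Then $\partial^2=\sum_aw^{ad}f=0$. The derivatives of $D_0$ are null-homotopies for the partials of $f$. So Lemma 7(1) gives
$$h(T)\le(2s)^9\big((d-1)/2\big)^N.$$

Let $g$ be the automorphism of $V^{\otimes9}$ that applies $\gamma$ to the last factor and then shifts the factors cyclically, $a\mapsto a+1$. Then $g\,\partial(wx)=\partial(x)\,g$. The supertrace of $g$ equals that of $\gamma$, namely $s(1-\zeta)$.

Thus $(\theta u)(x)=g\,u(wx)$ defines an automorphism $\theta$ of the complex $T$, of finite order. Tensor $T$ with the Koszul resolution of $S/\mathfrak m$. This gives a finite equivariant resolution of $T/\mathfrak mT=V^{\otimes9}$ by the complexes $T\otimes\bigwedge^i\mathbb C^N$, on which the automorphism acts as $\theta\otimes w^i$. Supertraces on homology are additive, so
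$$(1-w)^N\operatorname{str}\big(\theta\mid H(T)\big)=s(1-\zeta).$$

Since $\theta$ has finite order, this supertrace has absolute value at most $h(T)$. Also $s|1-\zeta|\ge1$ and $|1-w|\le2\pi/(9d)$. Hence $h(T)\ge(9d/2\pi)^N$. Comparing the two bounds on $h(T)$ gives
$$2\rho d=2s\ge(9/\pi)^{N/9}>1.12^N.\qquad∎$$

## 6. Proof of Theorem E

Put $r=\dim H^*(M;\mathbb Q)$ and $m=\dim M$. The minimal Hirsch–Brown model [AP] of the action is a complex
$$A=\mathbb Q[x_1,\dots,x_N]\otimes H^*(M;\mathbb Q),\qquad \deg x_i=2 .$$
Its differential has degree one and has entries in $\mathfrak m$, so it strictly lowers the degree in $H^*(M)$. Its homology is the rational cohomology of the orbit space, which is nonzero and vanishes above degree $m-N$. Counting monomials gives
$$1\le h(A)\le r\binom mN\le r\,(em/N)^N .$$

Reduce $A$ modulo a large prime $p$. By generic freeness, $h(A)$ is unchanged. Filter the last $p-j$ factors of $A_{[j]}$ by their degree in $H^*(M)$. Since $O\cong S^{\otimes j}$, the subquotients consist altogether of $r^{p-j}$ shifted copies of $A^{\otimes_kj}$. Together with Theorem 4 and Lemma 1, this gives
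$$\Big(\frac{ep}{\pi j}\Big)^{jN}\le h(A_{[j]})\le r^{p-j}h(A)^j\le r^p\Big(\frac{em}N\Big)^{jN}.$$
Let $p\to\infty$, with $j$ odd and $j/p\to N/(\pi em)$. Then $\log r\ge N^2/(\pi em)$. ∎
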